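\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[linktocpage=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\XX}{\mathbb{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\uw}{\underline{w}}
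\newcommand{\st}{\mathrm{st}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\title{Jantzen filtrations of Deligne--Lusztig representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Jantzen sum formula, in the defining characteristic, for the generic Deligne--Lusztig representations of a finite reductive group, with no restriction on the rank or on the torus. More generally we compute the composition factors and the exponent of the quotient of any two lattices with extremal socle. The lattices are realized in log crystalline cohomology, where partial Frobenius maps between Deligne--Lusztig varieties of non-reduced words take the place of intertwining operators.
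\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background and main result}
Let $p$ be a prime, let $k=\overline{\FF}_p$, and let $O$ be the ring of Witt vectors of $k$, with fraction field $K$. Let $G$ be a connected reductive group over $\FF_p$ whose derived group is simply connected and whose centre is a torus, and put $\Gamma=G(\FF_p)$. By restriction of scalars this covers $\mathrm{GL}_n(\FF_q)$, $\mathrm{U}_n(\FF_q)$ and $\mathrm{GSp}_{2n}(\FF_q)$ for all powers $q$ of $p$. We write $N$ for the number of positive roots of $G_k$.

Let $R$ be an absolutely irreducible $K\Gamma$-module, and let $\sigma$ be a constituent of multiplicity one of its reduction modulo $p$. Up to scaling there is a unique $\Gamma$-stable lattice $R^\sigma\subset R$ whose reduction has cosocle $\sigma$, and a unique one $R_\sigma$ whose reduction has socle $\sigma$. They are the analogues of the integral Weyl module and of its dual. We scale them so that the inclusion $R^\sigma\subset R_\sigma$ is \emph{saturated}, meaning that $R^\sigma\not\subset pR_\sigma$. The \emph{Jantzen filtration} is
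\[
\Fil^j=\mathrm{Im}\bigl(R^\sigma\cap p^jR_\sigma\longrightarrow R^\sigma/pR^\sigma\bigr),\qquad j\geq 0.
\]
For principal series, Jantzen \cite{Jan84} obtained such filtrations from intertwining operators and proved a formula for $\sum_{j\ge1}[\Fil^j]$. Haastert and Jantzen \cite{HJ90} then found analogous filtrations for the discrete series of $\mathrm{SL}_2(\FF_q)$ in the crystalline cohomology of a Deligne--Lusztig curve. This leaves the problem of finding the sum formula for an arbitrary group and an arbitrary torus. We solve it for generic characters.

Let $\XX$ be the weight lattice, $\Phi\supset\Phi^+$ the roots and $W$ the Weyl group. For $w\in W$ and $\lambda\in\XX$, let $R_w(\lambda)$ be the Deligne--Lusztig representation of the torus of type $w$ and the Teichm\"uller lift of $\lambda$, taken with the sign $(-1)^{\ell(w)}$. We call $\lambda$ \emph{$\delta$-generic} if
\[
\delta<|\pair{\lambda}{\beta}|<p-\delta\qquad\text{for all }\beta\in\Phi.
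\]
Every character of the torus comes from a weight with $|\pair\lambda\beta|\le p+1$ for all $\beta$, so only weights near a wall are excluded. Let $\mathrm{St}$ be the Steinberg module, of highest weight $\st$, and let $0<a_\beta<p$ be the residue of $\pair\lambda\beta$ modulo $p$. Consider the formal characters
\begin{equation}\label{eq:zc}
z(\lambda)=e^\lambda\ch\mathrm{St},\qquad
c_\beta(\lambda)=\sum_{j\geq0}\Bigl(z\bigl(\lambda-(jp+a_\beta)\beta\bigr)-z\bigl(\lambda-(j+1)p\beta\bigr)\Bigr).
\end{equation}
The first is the character of a baby Verma module for $G_1T$. By \cite{Jan81}, the reduction of a generic $R_w(\lambda)$ is obtained from $z(\lambda)$ by relabelling the simple constituents. We denote this relabelling by $\Sigma$ (Definition \ref{def:Sigma}). For $x\in W$, exactly one constituent of $z(\lambda)$ has the weight $\lambda+x(\st)$. Its image $\sigma_x$ under $\Sigma$ is called an \emph{extremal} constituent of $R_w(\lambda)$, and has multiplicity one.

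\begin{theorem}[Main Theorem]\label{main}
There is a constant $\delta$, depending only on the set of Dynkin types of the simple factors of $G_k$, with the following property. Let $w,x\in W$, let $\lambda$ be $\delta$-generic, and let $\Fil^\bullet$ be the Jantzen filtration attached to $R=R_w(\lambda)$ and $\sigma=\sigma_x$. Then
\[
\sum_{j\geq1}[\Fil^j]=\sum_{\beta\in x\Phi^+}\Sigma\bigl(c_\beta(\lambda)\bigr).
\]
Moreover $\Fil^0/\Fil^1\cong\sigma_x$, $\Fil^N\cong\sigma_{xw_0}$ and $\Fil^{N+1}=0$, and for every $y\in W$ the constituent $\sigma_y$ lies in the layer of index $\ell(x^{-1}y)$.
\end{theorem}

The right hand side is the image under $\Sigma$ of the sum formula for baby Verma modules \cite[\S6]{AJS94}. That formula concerns a deformation of the highest weight in characteristic $p$, whereas ours measures divisibility by $p$. We do not use Lusztig's character formula. For $\mathrm{GL}_n(\FF_q)$ the constant $\delta$ depends only on $n$.

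Apart from \cite{Jan84} and \cite{HJ90}, the relative position of such lattices was determined for $\mathrm{GL}_2(\FF_q)$ by Emerton--Gee--Savitt \cite[\S5]{EGS15}, and for principal series of $\mathrm{GL}_3(\FF_p)$ by Le \cite{Le18}. Le--Le~Hung--Levin--Morra \cite[\S1.3]{LLHLM20} treated all generic Deligne--Lusztig representations of $\mathrm{GL}_3(\FF_q)$, as an input to Breuil's lattice conjecture; their argument uses Galois deformation rings and Taylor--Wiles patching. For general tori in higher rank we know of no earlier result on relative positions. The composition factors are given in \cite{Jan81} and \cite{LLHLM24}, and Grosse-Kl\"onne \cite{GK07} introduced log crystalline lattices and expressed their reductions through Hodge cohomology.

\subsection*{Constructions}
To a word $\uw=(s_1,\dots,s_r)$ in the simple reflections, with product $w$, one attaches a compactified Deligne--Lusztig variety of dimension $r$ and a tame cover of it. As in \cite{GK07}, we take the $\lambda$-isotypic part $\mathbf M(\uw,\lambda)$ of the log crystalline cohomology of the cover. It is essential for us that $\uw$ need not be reduced.

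\begin{theorem}[= Theorem \ref{thm:lattice}]
If $\lambda$ is $\delta$-generic, then $\mathbf M(\uw,\lambda)$ is concentrated in degree $r$. Its cohomology is a lattice in $R_w(\lambda)$ whose reduction has socle $\sigma_1$ and cosocle $\sigma_{w_0}$.
\end{theorem}

For the proof we write the de Rham complex as the restriction to the diagonal of a complex on the square of the flag variety. The twists of this complex by small line bundles have the cohomology of line bundles on the flag variety, and a resolution of the diagonal finishes the argument. The computation of the twists is modelled on the intertwining functors of \cite{BB83} and \cite{BMR06}.

\subsection*{Properties}
Moving the first letter of a word to the end gives a purely inseparable morphism $\varphi$ of degree $p$ between Deligne--Lusztig varieties, which already appears in the proof of \cite[Theorem 1.6]{DL76}. The cone of $\varphi^*$ on crystalline cohomology is the cohomology of a complex whose terms are coherent sheaves in characteristic $p$ (Proposition \ref{prop:cone}). Its class is therefore an Euler characteristic, which we compute.

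\begin{theorem}[= Theorem \ref{thm:coker}]
If $\lambda$ is $\delta$-generic and $s_1=s_\alpha$, then $\varphi^*$ is injective, and its cokernel is killed by $p$ and has class $\Sigma(c_\alpha(\lambda))$.
\end{theorem}

Since any simple reflection can be made the first letter of a word for $w$, these maps connect the lattices $R_{\sigma_x}$ along any gallery of Weyl chambers. Theorem \ref{main} is obtained in Section \ref{sec:sum} by following a minimal gallery.

\subsection*{Byproducts and comments}

\begin{remark}[Relative positions]
Theorem \ref{thm:position} gives the class of $R_{\sigma_x}/R_{\sigma_y}$ for all $x,y\in W$, and shows that its exponent is $p^{\ell(x^{-1}y)}$. Corollary \ref{cor:distance} gives the distance from $R^{\sigma_x}$ to $R^\tau$ for every constituent $\tau$ of multiplicity one, extremal or not. Corollary \ref{cor:Frob} describes the cokernel of Frobenius on the crystalline cohomology of a Deligne--Lusztig variety.
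\end{remark}

\begin{remark}[What is not proved]
We do not obtain a sum formula for non-generic characters, and we have not tried to make $\delta$ explicit. The sum formula locates every constituent of multiplicity one in the filtration. For a constituent of higher multiplicity it gives only the sum of the indices of the layers containing it. We make no claim that the layers are semisimple.
\end{remark}

\subsection*{Notation and conventions}
We regard $G$ as a group over $k$ with Frobenius endomorphism $F$, and fix an $F$-stable Borel subgroup $B=TU$ with $F$-stable maximal torus $T$. The roots of $B$ are negative, $2\rho$ is the sum of the positive roots, and $w_0$ is the longest element of $W$. By our hypotheses $\XX/\ZZ\Phi$ is torsionfree, and we can fix $\eta\in\XX$ with $\pair\eta\alpha=1$ for all simple $\alpha$. We write $F\lambda=\lambda\circ F$. Thus $F$ acts on $\XX$ as $p$ times an automorphism of finite order of the based root datum. We put $\st=F\eta-\eta$. The image of $x\in W$ under $F$ is denoted $x^\dagger$, so that $xF=Fx^\dagger$ on $\XX$.

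Let $\cB=G/B$. The notations $\cL(\lambda)$, $H^j(\lambda)$, $\chi(\lambda)$ and $L(\lambda)$ are those of \cite{Jan03}. We write $\cL(\kappa,\nu)=\cL(\kappa)\boxtimes\cL(\nu)$, and $\Delta\subset\cB\times\cB$ is the diagonal. The pullback of a $G$-module $V$ by $F$ is $V^F$; it has the same restriction to $\Gamma$ as $V$. Square brackets denote classes, or Euler characteristics, in the Grothendieck group of $O\Gamma$-modules of finite length. For a lattice $M$ we write $\overline M=M/pM$.

Put $\|\nu\|=\max_{\beta\in\Phi}|\pair\nu\beta|$, and let $h$ be the largest Coxeter number of a simple factor. A number is \emph{bounded} if it is bounded in terms of the set of Dynkin types of the simple factors, and a weight is bounded if its norm is. Finitely many such bounds occur below, none depends on $\delta$, and $\delta$ is chosen large compared with all of them. Note that $p>2\delta$. From now on $w\in W$ is arbitrary and $\lambda$ is $\delta$-generic.

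\section{Generic modular representations}

This section contains the algebraic preliminaries. The first two subsections compare representations of $G_1T$, $G$ and $\Gamma$. The third records what we need about the diagonal of $\cB$.

\subsection{From $G_1T$ to $\Gamma$}
Write $\xi\in\XX$ as $\xi^0+F\xi^1$ with $\xi^0$ restricted. This is unique up to the lattice $\XX^0$ of weights of norm zero. The simple $G_1T$-modules, and also the simple $G_1B$-modules, are the $\widehat L(\xi)=L(\xi^0)\otimes F\xi^1$. Put $\widehat Z(\xi)=\Ind_B^{G_1B}\xi$, so that $z(\lambda)=\ch\widehat Z(\lambda+\st)$. The module $\widehat Z(\xi)$ has simple socle and simple cosocle, even over $G_1$. The socle is $\widehat L(\xi)$ and the cosocle contains the lowest weight \cite[II.3, II.9]{Jan03}.

Let $\XX(\lambda)$ be the set of $\xi$ such that $\xi-\st\in u\lambda+p\ZZ\Phi$ for some $u\in W$. The element $u=u_\xi$ is unique, because $\lambda$ lies in an open alcove for $W\ltimes p\ZZ\Phi$. This set is the linkage class of $\lambda+\st$. For $\|\nu\|\le\delta$ there is an exact translation functor $T_\nu$ on $G_1T$-modules with
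\[
T_\nu\widehat L(\xi)=\widehat L(\xi+u_\xi\nu),\qquad T_\nu\widehat Z(\xi)=\widehat Z(\xi+u_\xi\nu)\qquad(\xi\in\XX(\lambda)),
\]
see \cite[II.9.22]{Jan03}. We use the same symbol for its effect on characters.

The simple $k\Gamma$-modules are the $L(\mu)$ with $\mu$ restricted, and two of them are isomorphic exactly when the weights agree modulo $(F-1)\XX^0$ \cite[Appendix]{Her09}.

\begin{definition}\label{def:Sigma}
For $\xi\in\XX(\lambda)$ with $\|\xi^1\|\le\delta/2$, put
\[
\Sigma(\xi)=\Sigma_{w,\lambda}(\xi)=L(\xi^0+u_\xi w\xi^1)|_\Gamma .
\]
We extend $\ch\widehat L(\xi)\mapsto[\Sigma(\xi)]$ linearly.
\end{definition}

Since $\xi^0+\eta\equiv u_\xi\lambda$ modulo $p\XX$, the weight $\xi^0+u_\xi w\xi^1$ is restricted. Changing the decomposition of $\xi$ changes it by an element of $(F-1)\XX^0$. So $\Sigma(\xi)$ is a well-defined simple module. All constituents of $z(\lambda)$ have $\|\xi^1\|\le2h$. Note that the action of $W$ on $\ZZ[\XX]$ permutes the simple characters: $x$ sends $\ch\widehat L(\xi)$ to $\ch\widehat L(\xi^0+Fx^\dagger\xi^1)$.

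\begin{lemma}\label{lem:Sigma}
\leavevmode
\begin{enumerate}
\item The map $\xi\mapsto\Sigma(\xi)$ is injective.
\item For $x\in W$ put $w_x=x^{-1}wx^\dagger$ and $\lambda_x=x^{-1}\lambda$. Then $\Sigma_{w_x,\lambda_x}(x^{-1}c)=\Sigma_{w,\lambda}(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $\Sigma(\xi)\cong\Sigma(\zeta)$. After changing the decomposition of $\zeta$ we may assume $\xi^0+u_\xi w\xi^1=\zeta^0+u_\zeta w\zeta^1$. This gives
\[
u_\xi(\lambda+w\xi^1)-u_\zeta(\lambda+w\zeta^1)\in F(\xi^1-\zeta^1)+p\ZZ\Phi .
\]
Hence $(F-1)(\xi^1-\zeta^1)\in\ZZ\Phi$. As $F-1$ is injective on the torsionfree group $\XX/\ZZ\Phi$, we get $\xi^1-\zeta^1\in\ZZ\Phi$. So an element of $W\ltimes p\ZZ\Phi$ with linear part $u_\zeta^{-1}u_\xi$ carries $\lambda+w\xi^1$ to $\lambda+w\zeta^1$. These points lie in the same open alcove, so the element is trivial. It follows that $u_\xi=u_\zeta$, $\xi^1=\zeta^1$ and $\xi^0=\zeta^0$.

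(2) Applying $x^{-1}$ keeps $\xi^0$, and replaces $\xi^1$ by $(x^\dagger)^{-1}\xi^1$ and $u_\xi$ by $u_\xi x$. The product $u_\xi w\xi^1$ is unchanged when $w$ is replaced by $w_x$.
\end{proof}

Let $\widehat L_x$ be the constituent of $z(\lambda)$ having the weight $\lambda+x(\st)$, so that $\sigma_x$ is its image under $\Sigma$.

\begin{lemma}\label{lem:c}
Let $\beta\in\Phi$.
\begin{enumerate}
\item The character $c_\beta(\lambda)$ is a finite $\ZZ$-linear combination of characters $\ch\widehat L(\xi)$ with $\xi\in\XX(\lambda)$ and $\|\xi^1\|\le 2h$. For $\|\nu\|\le\delta$ we have $T_\nu c_\beta(\lambda)=c_\beta(\lambda+\nu)$.
\item The multiplicity of $\widehat L_x$ in $c_\beta(\lambda)$ is $0$ if $\beta\in x\Phi^+$, and is $1$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing the series, we find for any $x$ with $\beta\in x\Phi^+$ that
\begin{equation}\label{eq:z-c}
z(\lambda)-c_\beta(\lambda)=e^{\lambda+x(\st)}\,\frac{1-e^{-a_\beta\beta}}{1-e^{-\beta}}\prod_{\gamma\in x\Phi^+\smallsetminus\{\beta\}}\frac{1-e^{-p\gamma}}{1-e^{-\gamma}}.
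\end{equation}
Suppose first that $\beta$ is simple, and take $x=1$. Let $P\supset B$ be the minimal parabolic subgroup of $\beta$. The functor $\Ind_P^{G_1P}$ is exact, and multiplies characters by the product in \eqref{eq:z-c}. Write $\lambda+\st=\mu+F\mu'$ with $\pair\mu\beta=a_\beta-1$. Then \eqref{eq:z-c} is the character of $(\Ind_P^{G_1P}\Ind_B^P\mu)\otimes F\mu'$. Since $x^{-1}c_{x\beta}(\lambda)=c_\beta(x^{-1}\lambda)$, it follows that $z(\lambda)-c_\beta(\lambda)$ is the character of a $G_1T$-module for every root $\beta$. Its weights are weights of $z(\lambda)$. This gives the finiteness and the bound in (1).

We have $(1-e^{-p\beta})c_\beta(\lambda)=z(\lambda-a_\beta\beta)-z(\lambda-p\beta)$, and multiplication by $e^{-p\beta}$ permutes the simple characters with infinite orbits. So multiplicities in $c_\beta(\lambda)$ may be computed term by term in \eqref{eq:zc}. The terms belong to the class $\XX(\lambda)$, with $u=s_\beta$ and $u=1$ respectively, and $T_\nu$ carries them to the corresponding terms for $\lambda+\nu$. This proves (1).

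A simple module is determined by its highest weight with respect to $y\Phi^+$. So in a module whose weights are weights of $z(\lambda)$, the multiplicity of $\widehat L_y$ is that of the weight $\lambda+y(\st)$. In \eqref{eq:z-c} the weight $\lambda+x(\st)$ occurs once and $\lambda+xw_0(\st)$ does not occur. This proves (2).
\end{proof}

\begin{example}
Let $G=\mathrm{GL}_2$ and $\pair\lambda\alpha=a>0$. Then $z(\lambda)$ has two constituents, and $c_\alpha(\lambda)=\ch\widehat L_{s_\alpha}$. The module $\sigma_{s_\alpha}$ has dimension $p-a$. The module $\sigma_1$ has dimension $a+1$ if $w=1$, and $a-1$ if $w=s_\alpha$.
\end{example}

\subsection{Socles and cosocles}
Call a restricted weight $\mu$ \emph{deep} if every $\pair{\mu+\eta}{\beta}$ has distance from $p\ZZ$ at least $\delta$ minus a bounded amount. If $\mu$ is deep and $V$ is a $G$-module with bounded weights, then
\begin{equation}\label{eq:tensor}
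L(\mu)\otimes V\cong\bigoplus_{\tau\in\XX}L(\mu+\tau)^{\oplus\dim V_\tau}.
\end{equation}
Indeed, the characters agree by Brauer's formula and the translation principle \cite[II.5.8, II.7.17]{Jan03}. The weights $\mu+\tau$ lie in one open alcove, so distinct ones are not linked, and simple $G$-modules have no self-extensions.

The next lemma uses the filtration of $k[G/\Gamma]$ exploited by Bendel--Nakano--Pillen \cite{BNP12}.

\begin{lemma}\label{lem:restrict}
Let $E$ be a finite-dimensional $G$-module whose weights have norm at most $Cp$, with $C$ bounded, and let $\mu$ be deep. If $L(\mu)$ is a $\Gamma$-quotient (resp.\ a $\Gamma$-submodule) of $E$, then it is a $\Gamma$-constituent of a simple $G$-quotient (resp.\ a simple $G$-submodule) of $E$.
\end{lemma}

\begin{proof}
By duality it suffices to treat quotients. We have $\Hom_\Gamma(E,L(\mu))=\Hom_G(E,L(\mu)\otimes k[G/\Gamma])$. The Lang map identifies $k[G/\Gamma]$ with $k[G]$, on which $g$ acts through $(g,F(g))\in G\times G$. By \cite[II.4.20]{Jan03} it has an exhaustive ascending filtration with factors $H^0(-w_0\nu)\otimes H^0(\nu)^F$, for $\nu$ dominant. So for some $\nu$ there is a nonzero $G$-map
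\[
E\longrightarrow L(\mu)\otimes H^0(-w_0\nu)\otimes H^0(\nu)^F .
\]
The socle of $H^0(\nu)^F$ is $L(F\nu)$, hence $F\nu$ is a weight of $E\otimes L(\mu)^*\otimes H^0(-w_0\nu)^*$. Therefore $p\|\nu\|\le(C+h)p+\|\nu\|$, and $\nu$ is bounded. In particular $H^0(\nu)=L(\nu)$. By \eqref{eq:tensor} the target is a direct sum of simple modules $L(\mu-\tau)\otimes L(\nu)^F$, with $\tau$ a weight of $L(\nu)$. One of these is a quotient of $E$. Its restriction to $\Gamma$ contains $L(\mu)$, again by \eqref{eq:tensor}.
\end{proof}

Recall from \cite[II.9.13]{Jan03} that
\begin{equation}\label{eq:ind}
R^j\Ind_{G_1B}^G\widehat Z(\xi)=H^j(\xi),\qquad R^j\Ind_{G_1B}^G\widehat L(\xi)=L(\xi^0)\otimes H^j(\xi^1)^F .
\end{equation}
The following is a form of the known generic structure of line bundle cohomology, cf.\ \cite{And86}.

\begin{lemma}\label{lem:ind}
There is a bounded $n$ with the following property. Let $\|\xi\|\le hp$, let $\widehat L(\xi_-)$ be the cosocle of $\widehat Z(\xi)$, and let $\pair\kappa\alpha\ge n$ for all simple $\alpha$.
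\begin{enumerate}
\item The module $H^j(\xi+F\kappa)$ vanishes for $j\ne0$. For $j=0$ its $G_1$-cosocle is $L(\xi_-^0)\otimes H^0(\xi_-^1+\kappa)^F$.
\item The module $H^j(\xi-F\kappa)$ vanishes for $j\ne N$. For $j=N$ its $G_1$-socle is $L(\xi^0)\otimes H^N(\xi^1-\kappa)^F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the radical of the distribution algebra of $G_1$, with the adjoint action of $G$. The action of $J$ gives exact sequences of $G_1B$-modules
\[
J\otimes\widehat Z(\xi)\to\widehat Z(\xi)\to\widehat L(\xi_-)\to0,\qquad
0\to\widehat L(\xi)\to\widehat Z(\xi)\to J^*\otimes\widehat Z(\xi).
\]
All weights here have norm at most a bounded multiple of $p$. So every composition factor $\widehat L(\zeta)$ has bounded $\zeta^1$. By \eqref{eq:ind}, Kempf vanishing and Serre duality, there is a bounded $n$ such that $R\Ind_{G_1B}^G$ of any subquotient is concentrated in degree $0$ after twisting by $F\kappa$, and in degree $N$ after twisting by $-F\kappa$. The sequences therefore stay exact after twisting and inducing. Since $G_1$ is normal in $G$, the tensor identity turns the maps involving $J$ into the action of $J$ on the induced modules.
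\end{proof}

\subsection{The diagonal of the flag variety}

\begin{lemma}\label{lem:diag}
\leavevmode
\begin{enumerate}
\item There is a finite complex $\cP=(\cdots\to\cP_1\to\cP_0=\cO_{\cB\times\cB})$, whose terms are sums of line bundles $\cL(\kappa,\nu)$ with $\kappa,\nu$ bounded, such that the restriction $\cP_0\to\cO_\Delta$ defines a split epimorphism $\cP\to\cO_\Delta$ in the derived category.
\item In the $G$-equivariant Grothendieck group of $\cB\times\cB$ we have $[\cO_\Delta]=\sum_im_i[\cL(\kappa_i,\nu_i)]$, with $m_i\in\ZZ$ and $\kappa_i,\nu_i$ bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By taking external products we may assume that the root system is irreducible. Over $\ZZ$, resolve $\cO_\Delta$ by finite sums of powers of the ample bundle $\cL(2\rho,2\rho)$, starting with $\cO$. By flatness the resolution stays exact over $k$. Discard the terms beyond $\cP_{2N}$. The obstruction to splitting is a class in $\mathrm{Ext}^{2N+1}$ between coherent sheaves on a smooth projective variety of dimension $2N$, so it vanishes.

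(2) For a simple and simply connected group over $\mathbb C$, external products of line bundles generate the equivariant Grothendieck group \cite[\S4]{KK90}. Choose an expression for $[\cO_\Delta]$. Its validity can be tested at the $T$-fixed points, where it amounts to identities in $\ZZ[\XX]$. So it holds in every characteristic. Keeping only the terms with trivial central character, we may assume $\kappa_i+\nu_i\in\ZZ\Phi$. For general $G$, multiply the expressions for the simple factors, and lift the weights to $\XX$ without changing $\kappa_i+\nu_i\in\ZZ\Phi$.
\end{proof}

Let $\mathrm I$ be the linear map from characters of $G_1T$-modules to classes of $\Gamma$-modules given by $\mathrm I(\ch\widehat L(\xi))=[L(\xi^0)]\chi(\xi^1)$. By \eqref{eq:ind}, $[R\Ind_{G_1B}^GQ]=\mathrm I(\ch Q)$ for every finite-dimensional $G_1B$-module $Q$.

\begin{lemma}\label{lem:class}
Let $c$ be a combination of characters $\ch\widehat L(\xi)$ with $\xi\in\XX(\lambda)$ and $\xi^1$ bounded. Let $\mathbf K$ be a $\Gamma$-equivariant perfect complex on $\cB\times\cB$ such that
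\[
[\RG(\mathbf K\otimes\cL(\kappa,\nu))]=\mathrm I(e^{F\kappa}\,T_{w\nu}c)
\]
for all $\kappa$ and all $\|\nu\|\le\delta$. Then $[\RG(\mathbf K\otimes^L\cO_\Delta)]=\Sigma(c)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:diag}(2) we must show that $\sum_im_i\,\mathrm I(e^{F\kappa_i}T_{w\nu_i}c)=\Sigma(c)$. We may take $c=\ch\widehat L(\xi)$. For bounded $\nu$ put $\Theta(e^\nu)=[L(\xi^0+u_\xi w\nu)]$, and extend linearly. By \eqref{eq:tensor} and the $W$-invariance of Weyl characters, the sum is
\[
\sum_im_i\,[L(\xi^0+u_\xi w\nu_i)]\,\chi(\xi^1+\kappa_i)=\Theta\Bigl(\sum_im_i\,e^{\nu_i}\chi(\xi^1+\kappa_i)\Bigr).
\]
The argument of $\Theta$ is the class of $R\mathrm{pr}_{2*}(\cO_\Delta\otimes\cL(\xi^1,0))=\cL(\xi^1)$ in the equivariant Grothendieck group $\ZZ[\XX]$ of $\cB$. So the sum equals $\Theta(e^{\xi^1})=[\Sigma(\xi)]$.
\end{proof}

\section{Crystalline lattices}

We now construct lattices in $R_w(\lambda)$ and identify them. Fix a word $\uw=(s_1,\dots,s_r)$ with product $w$. Let $\alpha_i$ be the simple root of $s_i$, and put $\gamma_i=s_1\cdots s_{i-1}\alpha_i$ and $n_i(\lambda)=\pair{\lambda}{\gamma_i}$.

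\subsection{Deligne--Lusztig varieties of words}

\begin{construction}[cf.\ {\cite[\S9]{DL76}}]\label{con:DL}
Let $Z$ be the variety of $(b_0,\dots,b_r)\in\cB^{r+1}$ such that each pair $(b_{i-1},b_i)$ is in relative position $1$ or $s_i$. Both $b_0$ and $b_r$ exhibit $Z$ as a tower of $\mathbb P^1$-bundles over $\cB$. Let $D_i=\{b_{i-1}=b_i\}$, $D=\sum D_i$ and $\cL_i(\nu)=b_i^*\cL(\nu)$. Put
\[
q=(Fb_0,b_r)\colon Z\longrightarrow\cB\times\cB,\qquad \overline X=q^{-1}(\Delta),\qquad X=\overline X\smallsetminus D .
\]
Choose representatives $\dot s_i$, and let $Y$ be the variety of $(g_0U,\dots,g_rU)$ with $g_{i-1}^{-1}g_i\in U\dot s_iU$ and $g_rU=F(g_0)U$. It is a $\Gamma$-equivariant torsor over $X$ under the finite group $T_w=\{t\in T: F(t)=w^{-1}(t)\}$, where $t$ multiplies $g_i$ on the right by $s_i\cdots s_1(t)$. By Lang's theorem its isomorphism class does not depend on the $\dot s_i$. Let $\pi\colon\overline Y\to\overline X$ be the normalization of $\overline X$ in $Y$.
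\end{construction}

The map $b_r$ is smooth on every intersection of the $D_i$, and $dF=0$. Hence $\overline X$ is smooth and projective of dimension $r$, it meets $D$ in a strict normal crossings divisor, and
\begin{equation}\label{eq:forms}
\Omega^1_{\overline X}(\log D)=\Omega^1|_{\overline X},\qquad\text{where }\Omega^\bullet:=\Omega^\bullet_{Z/\cB}(\log D)
\end{equation}
is taken relative to $b_r$. The group $T_w$ has order prime to $p$. By Abhyankar's lemma $\overline Y$, with the log structure of its boundary, is Kummer \'etale over $(\overline X,D)$.

Away from $D_i$, sections of $\cL_i(\nu)$ and of $\cL_{i-1}(s_i\nu)$ are the same functions of the pair $(g_{i-1}U,g_iU)$. A calculation in $\mathrm{SL}_2$ shows that this identification extends to an equivariant isomorphism
\begin{equation}\label{eq:step}
\cL_i(\nu)\cong\cL_{i-1}(s_i\nu)\bigl(\pair{\nu}{\alpha_i}D_i\bigr).
\end{equation}
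By iteration we obtain, for every $\mu\in\XX$,
\begin{equation}\label{eq:total}
\cL_r(w^{-1}\mu)\Bigl(\sum_in_i(\mu)D_i\Bigr)\cong\cL_0(\mu).
\end{equation}

Let $L_\lambda\subset\pi_*\cO_{\overline Y}$ be the line bundle of functions with $f(yt)=\lambda(t)^{-1}f(y)$ for $t\in T_w$. The corresponding summand of the log de Rham complex of $\overline Y$ is
\[
\DR(\uw,\lambda)=\Omega^\bullet_{\overline X}(\log D)\otimes L_\lambda .
\]
Let $\mathbf M(\uw,\lambda)$ be the corresponding summand of the log crystalline cohomology $\RG(\overline Y/O)$. We use the same convention on isotypic parts to define $R_w(\lambda)$, so $R_1(\lambda)$ is induced from the Teichm\"uller lift of $\lambda$.

\begin{fact}[{\cite[\S6]{Kat89}, \cite{Shi02}; see also \cite{GK07}}]\label{fact:crys}
The complex $\RG(\overline Y/O)$ is perfect and functorial in the log scheme $\overline Y$. Log crystalline cohomology is computed locally by the log de Rham complex of a log smooth lift, and its derived reduction modulo $p$ is log de Rham cohomology. After inverting $p$, $\RG(\overline Y/O)$ is the rigid cohomology of $Y$.
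\end{fact}

\begin{lemma}\label{lem:DL}
We have $\sum_j(-1)^jH^j(\mathbf M(\uw,\lambda))[1/p]=(-1)^rR_w(\lambda)$ as virtual representations.
\end{lemma}

\begin{proof}
The Lefschetz number of an element of $\Gamma\times T_w$ on the compactly supported $\ell$-adic cohomology of $Y$ is an integer. It is determined by counting the fixed points of the composites of that element with powers of Frobenius \cite[3.3]{DL76}. By the trace formula \cite{ELS93} and Poincar\'e duality \cite{Ber97}, rigid cohomology gives the same integer. For a reduced word the lemma is now the definition of $R_w(\lambda)$.

A braid move does not change $Y$. It remains to see that Lefschetz numbers are unchanged on deleting two letters $s_i=s_{i+1}=s_\alpha$. We follow the proof of \cite[Theorem 1.6]{DL76}, taking $\dot s_i=\dot s_{i+1}$ in the root $\mathrm{SL}_2$. The closed part $b_{i-1}=b_{i+1}$ of $Y$ is an affine line bundle over the variety of the shorter word. On the open part $g_iU$ is determined by its two neighbours, and the condition on these is $g_{i-1}^{-1}g_{i+1}\in U\dot s_i\alpha^\vee(\mathbb G_m)U$. Consider the group of tuples $(t_j)_{j\ne i}$ in $T$ with
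\[
t_j=s_j(t_{j-1})\quad(j\ne i,i+1),\qquad t_{i+1}\in t_{i-1}\alpha^\vee(\mathbb G_m),\qquad t_r=F(t_0).
\]
It is diagonalizable of dimension one and contains $T_w$. It acts freely on the open part, commuting with $\Gamma$. Lefschetz numbers can be computed on the fixed locus of a commuting torus \cite[10.15]{DM91}, so those of the open part vanish.
\end{proof}

\begin{lemma}\label{lem:L}
There are integers $\tilde n_i\in\{n_i(\lambda),n_i(\lambda)-1\}$ such that $L_\lambda=\cL_r(w^{-1}\lambda)(\sum\tilde n_iD_i)|_{\overline X}$. Sections of $\cL(w^{-1}\lambda)$ pull back under $b_r$ to horizontal sections.
\end{lemma}

\begin{proof}
Over $X$, the sections of $\cL_r(w^{-1}\lambda)$ are exactly the $\lambda$-isotypic functions on $Y$. Those pulled back from $\cB$ are functions of $F(g_0)$, so they have zero differential.

Let $\varepsilon\in\XX\otimes\mathbb Q$ solve $(F-w)\varepsilon=\lambda$. Then $\|\varepsilon\|\le\|\lambda\|/(p-1)<1$. Put $\tau=w^{-1}\lambda+\varepsilon$, so that $(F-w)\tau=Fw^{-1}\lambda$, and choose $e>0$ with $e\tau\in\XX$. On $\overline X$ we have $\cL_r(\nu)=\cL_0(F\nu)$. So \eqref{eq:total} gives
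\[
\cL_r(w^{-1}\lambda)^{\otimes e}=\cL_r(e\tau)\otimes\cL_0(-ew\tau)\cong\cO\Bigl(-\sum_ie\pair{w\tau}{\gamma_i}D_i\Bigr),
\]
compatibly with the description of sections as functions on $Y$. A local generator of $\cL_r(w^{-1}\lambda)$ is therefore a function of valuation $\pair{w\tau}{\gamma_i}=n_i(\lambda)+\pair{w\varepsilon}{\gamma_i}$ along $D_i$, where an equation of $D_i$ has valuation $1$. We take for $\tilde n_i$ the floor of this number.
\end{proof}

\subsection{The relative de Rham complex}
The differential of $\Omega^\bullet$ kills functions of $b_r$ and functions of $Fb_0$. So it is linear over $q^{-1}\cO_{\cB\times\cB}$. For $n\in\ZZ^r$ we may thus form the $\Gamma$-equivariant complex of $q^{-1}\cO_{\cB\times\cB}$-modules
\[
\cK(n)=\Omega^\bullet\Bigl(\sum_in_iD_i\Bigr)\otimes q^*\cL(\eta,\,w^{-1}\lambda-\eta).
\]

\begin{lemma}\label{lem:residue}
Up to equivariant quasi-isomorphism of $q^{-1}\cO_{\cB\times\cB}$-modules, $\cK(n)$ depends only on the integers $\lfloor n_i/p\rfloor$.
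\end{lemma}

\begin{proof}
Lowering $n_i$ by one gives a subcomplex. Let $t_i$ be an equation of $D_i$ belonging to a local system of relative coordinates. On the quotient, contraction with $t_i\partial/\partial t_i$ is a homotopy from $-n_i$ to zero. So the quotient is acyclic if $p\nmid n_i$.
\end{proof}

For a perfect complex $\mathcal F$ on $\cB\times\cB$ we put
\[
\mathbf H(\mathcal F)=\RG\bigl(\cB\times\cB,\ Rq_*\cK(n(\lambda))\otimes^L\mathcal F\bigr)[r].
\]

\begin{proposition}\label{prop:H}
There are $\Gamma$-equivariant isomorphisms
\begin{enumerate}
\item $\mathbf H(\cO_\Delta)\cong\mathbf M(\uw,\lambda)\otimes^L_Ok\,[r]$;
\item $\mathbf H(\cL(\kappa,\nu))\cong\RG(\cB,\cL(\lambda+w\nu+\st+F\kappa))$ for all $\kappa$ and all $\|\nu\|\le\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $\overline X$ has codimension $N$ in $Z$, the map $q$ is Tor-independent of $\Delta$. By Lemma \ref{lem:residue} we may replace $n(\lambda)$ by $\tilde n$. The bundle $\cL(\eta,-\eta)$ is trivial on $\Delta$. So \eqref{eq:forms} and Lemma \ref{lem:L} identify the restriction of $\cK(\tilde n)$ to $\overline X$ with $\DR(\uw,\lambda)$. Now apply the projection formula and Fact \ref{fact:crys}.

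(2) By Lemma \ref{lem:residue} we may replace $n(\lambda)$ by $n(\lambda+w\nu)$. By \eqref{eq:total}, the terms of the twisted complex are then $\Omega^j\otimes\cL_r(-\eta)\otimes\cL_0(\lambda+w\nu+F\eta+F\kappa)$. It suffices to prove that
\begin{equation}\label{eq:push}
Rb_{0*}\bigl(\Omega^j\otimes\cL_r(-\eta)\bigr)=\begin{cases}\cL(-\eta)&\text{if }j=r,\\0&\text{if }j<r.\end{cases}
\end{equation}
The tower $b_r$ filters $\Omega^1$ with graded pieces $\Omega_i=\cL_{i-1}(-\alpha_i)(D_i)$. By \eqref{eq:step} we have $\Omega_i\cong\cL_{i-1}(-\eta)\otimes\cL_i(\eta)$. So $\Omega^j\otimes\cL_r(-\eta)$ is filtered by the line bundles $\cL_r(-\eta)\otimes\bigotimes_{i\in I}\Omega_i$, for subsets $I\subset\{1,\dots,r\}$ of size $j$. Push such a bundle forward along the $\mathbb P^1$-bundle that forgets $b_r$. If $r\notin I$, it has degree $-1$ on the fibres and the result is zero. If $r\in I$, it is the pullback of $\cL_{r-1}(-\eta)\otimes\bigotimes_{i\in I\smallsetminus\{r\}}\Omega_i$. Induction on $r$ gives \eqref{eq:push}.
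\end{proof}

\subsection{Identification of the lattice}
The proof below embeds the reduction of the lattice in a Weyl module of non-restricted highest weight. For $\mathrm{GL}_3$ such embeddings were constructed algebraically in \cite{LLHLM20}.

\begin{theorem}\label{thm:lattice}
The complex $\mathbf M(\uw,\lambda)$ is a free $O$-module $M=M(\uw,\lambda)$ placed in degree $r$. The representation $M[1/p]$ is $R_w(\lambda)$, and is absolutely irreducible. The reduction $\overline M$ has class $\Sigma(z(\lambda))$, socle $\sigma_1$ and cosocle $\sigma_{w_0}$.
\end{theorem}

\begin{proof}
Put $\zeta=\lambda+\st$, and note that $\|\zeta+w\nu\|\le hp$ whenever $\|\nu\|\le\delta$. Let $\cP$ be as in Lemma \ref{lem:diag}. Choose a bounded dominant weight $\kappa$ which satisfies the hypothesis of Lemma \ref{lem:ind} even after adding any of the weights occurring in $\cP$.

Twist $\cP$ by $\cL(\kappa,-\kappa)$, which is trivial on $\Delta$. By Proposition \ref{prop:H}(2) and Lemma \ref{lem:ind}(1), $\mathbf H$ of each term is concentrated in degree $0$. Since $\cO_\Delta$ is a direct summand of the twisted complex, $\mathbf H(\cO_\Delta)$ lives in degrees $\le0$. Moreover restriction to $\Delta$ gives a surjection
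\begin{equation}\label{eq:surj}
H^0(\zeta-w\kappa+F\kappa)\twoheadrightarrow H^0\mathbf H(\cO_\Delta).
\end{equation}
Dually, $\cO_\Delta^\vee=\Delta_*\cL(2\rho)[-N]$ is a direct summand of $\cP^\vee$. Twist by $\cL(-\kappa-2\rho,\kappa)$. By Lemma \ref{lem:ind}(2), $\mathbf H$ of each term is now concentrated in degree $N$. So $\mathbf H(\cO_\Delta)$ lives in degrees $\ge0$, and we get an injection
\begin{equation}\label{eq:inj}
H^0\mathbf H(\cO_\Delta)\hookrightarrow H^N(\zeta+w\kappa-F(\kappa+2\rho)).
\end{equation}
Although $\cP$ is not equivariant, both maps are $\Gamma$-equivariant, because they come from $\cO\to\cO_\Delta$ and its dual.

By Proposition \ref{prop:H}(1), the perfect complex $\mathbf M(\uw,\lambda)$ is a free module $M$ in degree $r$, with $\overline M=H^0\mathbf H(\cO_\Delta)$. Lemma \ref{lem:DL} identifies $M[1/p]$. Lemma \ref{lem:class} and Proposition \ref{prop:H}(2) give $[\overline M]=\Sigma(z(\lambda))$. In particular each $\sigma_x$ has multiplicity one, by Lemma \ref{lem:Sigma}(1).

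Let $\widehat L(\xi)=\widehat L_{w_0}$ be the cosocle of $\widehat Z(\zeta)$, and put $u=u_\xi$. By translation, the cosocle of $\widehat Z(\zeta-w\kappa)$ is $L(\xi^0-uw\kappa)\otimes F\xi^1$. Let $\sigma$ be a simple quotient of $\overline M$; its highest weight is deep. By \eqref{eq:surj} and Lemmas \ref{lem:restrict} and \ref{lem:ind}, $\sigma$ is a constituent of
\[
L(\xi^0-uw\kappa)\otimes H^0(\xi^1+\kappa).
\]
Every weight of the second factor has the form $uw(\xi^1+\kappa-\gamma)$, with $\gamma$ a bounded sum of positive roots. So \eqref{eq:tensor} gives $\sigma=\Sigma(\xi-F\gamma)$ for such a $\gamma$. By the injectivity of $\Sigma$, the module $\widehat L(\xi)\otimes(-F\gamma)$ is a constituent of $z(\lambda)$. But $\widehat L(\xi)$ contains the lowest weight of $z(\lambda)$, so $\gamma=0$. Thus the cosocle of $\overline M$ is $\sigma_{w_0}$.

In the same way, \eqref{eq:inj} shows that a simple submodule of $\overline M$ is a constituent of
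\[
L(\zeta^0+w\kappa)\otimes H^N(\zeta^1-\kappa-2\rho).
\]
The second factor is dual to $H^0(\kappa-\zeta^1)$, so it has lowest weight $\zeta^1-\kappa$. The submodule is therefore $\Sigma(\zeta+F\gamma)$, with $\gamma$ a bounded sum of positive roots. As $\zeta$ is the highest weight of $z(\lambda)$, we get $\gamma=0$, and the socle is $\sigma_1$.

Finally, let $e\in O\Gamma$ be a primitive idempotent belonging to $\sigma_{w_0}$. Then $eM$ has rank one and generates $M$. So the endomorphisms of $M[1/p]$ are scalars, and it is absolutely irreducible.
\end{proof}

\section{The partial Frobenius}

In this section we compare the lattice of a word with the lattice of its cyclic shift. Assume $r\ge1$, and put $s=s_1$ and $\alpha=\alpha_1$. Let $\uw'=(s_2,\dots,s_r,s^\dagger)$, a word for $sws^\dagger$, with $F(\dot s_1)$ as the representative of its last letter. Objects attached to $\uw'$ carry a prime.

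\subsection{The cone}
Define
\[
\varphi\colon Y\longrightarrow Y',\qquad(g_0U,\dots,g_rU)\longmapsto(g_1U,\dots,g_rU,F(g_1)U).
\]
It commutes with $\Gamma$, and intertwines the torus actions through $t\mapsto s(t)$. The same formula defines $\overline X\to\overline X'$, hence a morphism of log schemes $\overline Y\to\overline Y'$. We get
\[
\varphi^*\colon\mathbf M(\uw',s\lambda)\longrightarrow\mathbf M(\uw,\lambda).
\]

Let $Z_1$ be the variety of tuples $(b_1,\dots,b_r)$ attached to the word $(s_2,\dots,s_r)$. Let $Z^\flat$ be the variety of $(b^\flat,b_1,\dots,b_r)\in\cB\times Z_1$ such that $(b^\flat,Fb_1)$ is in relative position $1$ or $s^\dagger$, and let $D^\flat=\{b^\flat=Fb_1\}$. Setting $b^\flat=Fb_0$ defines $f\colon Z\to Z^\flat$. This is the relative Frobenius of the $\mathbb P^1$-bundle $Z\to Z_1$, and $f^*D^\flat=pD_1$. We have $q=q^\flat f$, with $q^\flat=(b^\flat,b_r)$. The preimage of $\Delta$ under $q^\flat$ is $\overline X'$, and the base change of $f$ to it is $\varphi$.

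The next proposition is a one-variable version of the local calculation behind the theorems of Mazur and Ogus on Frobenius and the Hodge filtration \cite[\S8]{BO78}. It does not use genericity.

\begin{proposition}\label{prop:cone}
Let $\mathcal C$ be the termwise cokernel of $\varphi^*\colon\DR(\uw',s\lambda)\to\varphi_*\DR(\uw,\lambda)$. The natural maps form an exact triangle
\[
\mathbf M(\uw',s\lambda)\xrightarrow{\ \varphi^*\ }\mathbf M(\uw,\lambda)\longrightarrow\RG(\overline X',\mathcal C).
\]
\end{proposition}

\begin{proof}
View the two crystalline complexes as complexes of \'etale sheaves on $\overline X'$. The cone of $\varphi^*$ maps to its derived reduction modulo $p$. That reduction is the cone on de Rham complexes, which maps to $\mathcal C$. We claim that the composite is a quasi-isomorphism. This can be checked locally, and before taking isotypic parts.

Choose local coordinates $t_1,\dots,t_r$ of $Z$ relative to $b_r$, each a unit or an equation of the corresponding $D_i$. We take $t_1$ to be an affine coordinate on the fibres of $Z\to Z_1$, and the others to come from $Z_1$. Then $\varphi$ is the base change of $(t_1,\dots,t_r)\mapsto(t_1^p,t_2,\dots,t_r)$ along a map $\overline X'\to\mathbb A^r$. This map is \'etale by \eqref{eq:forms} and flat descent.

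\'Etale locally, $\overline Y'$ is a disjoint union of covers obtained by adjoining the monomials $t^a$ with $a\in\Lambda'\cap\mathbb Q^r_{\ge0}$. Here $\Lambda'$ is a lattice containing $p\ZZ\oplus\ZZ^{r-1}$ with index prime to $p$. Since $Y$ is the pullback of $Y'$, the corresponding piece of $\overline Y$ is given by $\Lambda=\Lambda'+\ZZ^r$. Note that $\Lambda'$ is the kernel of the map $\Lambda\to\FF_p$ sending $a$ to the class of $a_1$. Lift the \'etale map over $O$. The monomial description then lifts $\overline Y$, $\overline Y'$ and $\varphi$ to log smooth formal schemes $\mathcal Y\to\mathcal Y'$.

The log de Rham complex of $\mathcal Y$ is graded by $a_1\in\FF_p$. On a summand with $a_1\ne0$, the Lie derivative along $t_1\partial/\partial t_1$ is congruent to $a_1$ modulo $p$, so it is invertible. It is also homotopic to zero. Such a summand is therefore acyclic, and so is its reduction. As a graded module, the summand with $a_1=0$ is $A\oplus(d\log t_1\wedge A)$, where $A$ is the exterior algebra over $\cO_{\mathcal Y'}$ on $d\log t_2,\dots,d\log t_r$. The map $\varphi^*$ is injective, with image $A\oplus(p\,d\log t_1\wedge A)$. Its cokernel in this summand is killed by $p$, hence agrees with the cokernel of its reduction. This proves the claim.
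\end{proof}

\subsection{The class of the cokernel}
Write $\pair\lambda\alpha=mp+a$ with $a=a_\alpha$. Let $\Omega_\flat^\bullet$ be the graded pullback to $Z^\flat$ of $\Omega^\bullet_{Z_1/\cB}(\log\sum_{i\ge2}D_i)$. For $n\in\ZZ^r$ with $\lfloor n_1/p\rfloor=m$, put
\[
\cA(n)=\Omega_\flat^\bullet\Bigl(mD^\flat+\sum_{i\ge2}n_iD_i\Bigr)\otimes q^{\flat*}\cL(\eta,\,w^{-1}\lambda-\eta)\ \subset\ f_*\cK(n).
\]
Since $\cO_{Z^\flat}$ is locally generated by $\cO_{Z_1}$ and $t_1^p$, this is a subcomplex, and its terms are subbundles. The proof of Lemma \ref{lem:residue} applies to $\cA(n)$ for the indices $i\ge2$. So $\cA(n)$ also depends only on the $\lfloor n_i/p\rfloor$, up to quasi-isomorphism.

\begin{lemma}\label{lem:image}
The image of $\DR(\uw',s\lambda)\to\varphi_*\DR(\uw,\lambda)$ is $\cA(\tilde n)|_{\overline X'}$.
\end{lemma}

\begin{proof}
Over $X'$, the $s\lambda$-isotypic functions on $Y'$ are the sections of $\cL_r(w^{-1}\lambda)$, where $b_r$ is the coordinate on $Z^\flat$. Such a function extends to $\overline Y'$ exactly when its pullback extends to $\overline Y$. By Lemma \ref{lem:L} and $f^*D^\flat=pD_1$, this proves the assertion in degree $0$.

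Log $1$-forms on $\overline X'$ are locally restrictions of log $1$-forms on $Z^\flat$. These are generated by forms from $Z_1$, together with the form $d\log(t_1^p)$, which pulls back to zero. By \eqref{eq:forms}, their image is $\Omega^1_\flat|_{\overline X'}$. Now take exterior powers.
\end{proof}

\begin{lemma}\label{lem:A}
We have $(-1)^r[\RG(\overline X',\cA(\tilde n)|_{\overline X'})]=\Sigma(z(\lambda)-c_\alpha(\lambda))$.
\end{lemma}

\begin{proof}
The subvariety $\overline X'$ has codimension $N$ in $Z^\flat$, so $q^\flat$ is Tor-independent of $\Delta$. By Lemmas \ref{lem:class} and \ref{lem:c}(1), it suffices to prove that
\[
(-1)^r\bigl[\RG(Z^\flat,\cA(\tilde n)\otimes q^{\flat*}\cL(\kappa,\nu))\bigr]=\mathrm I\bigl(e^{F\kappa}(z(\lambda+w\nu)-c_\alpha(\lambda+w\nu))\bigr)
\]
for $\|\nu\|\le\delta$. We may replace $\tilde n$ by $n(\lambda+w\nu)$. The assertion is then the case $\nu=0$ for the weight $\lambda+w\nu$. The calculation below uses only that the weight lies in an open alcove, so we assume $\nu=0$.

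Let $S$ be the variety of pairs $(b^\flat,b_1)$. Apply \eqref{eq:total} and \eqref{eq:push} to the word $(s_2,\dots,s_r)$. They show that all terms of $\cA(n(\lambda))$ have zero direct image on $S$, except the term of degree $r-1$. That term gives $\cL_1(s\lambda-\eta)(mD^\flat)\otimes b^{\flat*}\cL(\eta)$. By \eqref{eq:step} we have $\cO(D^\flat)=\cL_1(F\eta)\otimes b^{\flat*}\cL(-s^\dagger\eta)$. So this line bundle is
\[
\cL_1(\mu)\otimes b^{\flat*}\cL(\eta-ms^\dagger\eta),\qquad\mu=s\lambda-\eta+mF\eta .
\]
Let $G$ act on $b^\flat$ through $F$. Then $b^\flat\colon S\to\cB=G/G_1B$ is equivariant, with fibre $G_1P/B$, where $P$ is the minimal parabolic subgroup of $\alpha$. Since $\pair\mu\alpha=-a-1$, the direct image of our line bundle is concentrated in degree $1$. It is the homogeneous bundle of the $G_1B$-module
\[
Q=\bigl(\Ind_P^{G_1P}R^1\Ind_B^P\mu\bigr)\otimes F(\eta-ms^\dagger\eta).
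\]
The weights of $R^1\Ind_B^P\mu$ are $\mu+j\alpha$ for $1\le j\le a$. Using $Fs^\dagger\eta=F\eta-p\alpha$, we find
\[
\mu+a\alpha+F(\eta-ms^\dagger\eta)=s\lambda+(a+mp)\alpha+\st=\lambda+\st .
\]
By \eqref{eq:z-c} it follows that $\ch Q=z(\lambda)-c_\alpha(\lambda)$. The complex we wanted to compute is $R\Ind_{G_1B}^G(Q\otimes F\kappa)[-r]$, which has the required class.
\end{proof}

\begin{theorem}\label{thm:coker}
The map $\varphi^*\colon M(\uw',s\lambda)\to M(\uw,\lambda)$ is injective. Its cokernel is killed by $p$, and has class $\Sigma_{w,\lambda}(c_\alpha(\lambda))$.
\end{theorem}

\begin{proof}
Both $\lambda$ and $s\lambda$ are $\delta$-generic. By Theorem \ref{thm:lattice}, the first two terms of the triangle in Proposition \ref{prop:cone} are free modules in degree $r$. The cohomology of $\mathcal C$ is killed by $p$. Hence $\varphi^*$ is injective, the cohomology of $\mathcal C$ is concentrated in degree $r$, and the natural equivariant map $\mathrm{Coker}(\varphi^*)\to H^r(\overline X',\mathcal C)$ is an isomorphism. By Theorem \ref{thm:lattice} and Lemmas \ref{lem:image} and \ref{lem:A}, its class is
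\[
(-1)^r[\RG(\overline X',\mathcal C)]=\Sigma(z(\lambda))-\Sigma(z(\lambda)-c_\alpha(\lambda))=\Sigma(c_\alpha(\lambda)).\qedhere
\]
\end{proof}

\section{The sum formula}\label{sec:sum}

We now compose the partial Frobenius maps. Put $R=R_w(\lambda)$ and $\Sigma=\Sigma_{w,\lambda}$. For a simple module $\tau$, let $e_\tau\in O\Gamma$ be a primitive idempotent belonging to it. The multiplicity of $\tau$ in a module $Q$ of finite length is the length of $e_\tau Q$. If $\tau$ has multiplicity one in the reduction of $R$, then $e_\tau R$ is a line, and the lattices with cosocle $\tau$ are those generated by a nonzero vector on it. This gives the uniqueness of $R^\tau$, and that of $R_\tau$ follows by duality; compare \cite[Lemma 4.1.1]{EGS15}.

\begin{theorem}\label{thm:position}
For $x\in W$, the lattices $R_{\sigma_x}$ and $R^{\sigma_{xw_0}}$ agree up to scaling. For $x,y\in W$, scale so that $R_{\sigma_y}\subset R_{\sigma_x}$ is saturated. Then
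\[
[R_{\sigma_x}/R_{\sigma_y}]=\sum_{\beta\in x\Phi^+\smallsetminus y\Phi^+}\Sigma(c_\beta(\lambda)),
\]
and the quotient has exponent $p^{\ell(x^{-1}y)}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:lattice} to the pair $(w_x,\lambda_x)$ of Lemma \ref{lem:Sigma}(2). By that lemma, any word for $w_x$ gives a lattice $M_x$ in $R_{w_x}(\lambda_x)$ whose reduction has socle $\sigma_x$ and cosocle $\sigma_{xw_0}$. By uniqueness, the isomorphism class of $M_x$ does not depend on the word.

Given a simple reflection $s=s_\alpha$, choose a word for $w_x$ beginning with $s$, by putting $s$ in front of a word for $sw_x$. Its shift is a word for $w_{xs}$, and $s\lambda_x=\lambda_{xs}$. Theorem \ref{thm:coker} gives an injection $M_{xs}\to M_x$. Its cokernel is killed by $p$, and has class
\[
\Sigma_{w_x,\lambda_x}(c_\alpha(\lambda_x))=\Sigma(c_{x\alpha}(\lambda)).
\]
In particular all the $M_x$ are lattices in $R$, which proves the first assertion.

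Now let $x^{-1}y=s_1\cdots s_l$ be a reduced expression, with simple roots $\alpha_1,\dots,\alpha_l$. The roots $xs_1\cdots s_{i-1}\alpha_i$ are exactly the elements of $x\Phi^+\smallsetminus y\Phi^+$. Composing $l$ injections, we get $M_y\subset M_x$ with quotient of the stated class, killed by $p^l$. By Lemma \ref{lem:c}(2), $\sigma_x$ does not occur in the quotient, so the inclusion is saturated. By the same lemma $\sigma_{xw_0}$ occurs $l$ times. So $e_{\sigma_{xw_0}}(M_x/M_y)$ is a cyclic $O$-module of length $l$, and the exponent is exactly $p^l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $M'=R^{\sigma_x}$ and $M=R_{\sigma_x}$, with $M'\subset M$ saturated. Multiplication by $p^{-j}$ gives
\[
\Fil^j\cong(p^{-j}M'\cap M)/(p^{1-j}M'\cap M).
\]
Hence $\sum_{j\ge1}[\Fil^j]=[M/M']$. By Theorem \ref{thm:position} we have $M'=R_{\sigma_{xw_0}}$ up to scaling, and the case $y=xw_0$ of that theorem is the sum formula.

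The quotient $M/M'$ has exponent $p^N$. So $\Fil^{N+1}=0$, and $\Fil^N$ is the image of the nonzero map $p^N\colon\overline M\to\overline{M'}$. This image has socle and cosocle $\sigma_{xw_0}$. That constituent has multiplicity one, so the image is simple. Likewise $\Fil^0/\Fil^1$ is the image of $\overline{M'}\to\overline M$, and is $\sigma_x$.

A constituent of multiplicity one lies in the layer whose index is its multiplicity in $\sum_{j\geq1}[\Fil^j]$. For $\sigma_y$ this is $|x\Phi^+\smallsetminus y\Phi^+|=\ell(x^{-1}y)$, by Lemma \ref{lem:c}(2).
\end{proof}

The sum formula also controls lattices whose cosocle is not extremal.

\begin{corollary}\label{cor:distance}
Let $\tau=\Sigma(\xi)$ be a constituent of multiplicity one of the reduction of $R$, let $x\in W$, and put
\[
d=\sum_{\beta\in x\Phi^+}[c_\beta(\lambda):\widehat L(\xi)].
\]
If $R^\tau\subset R^{\sigma_x}$ is a saturated inclusion, then $p^dR^{\sigma_x}\subset R^\tau$, and this inclusion is saturated.
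\end{corollary}

\begin{proof}
Write $\sigma=\sigma_x$. A saturated inclusion whose source has cosocle $\tau$ is an equality on $e_\tau$-parts. A saturated inclusion whose target has socle $\sigma$ is an equality on $e_\sigma$-parts. Take $R^\sigma\subset R_\sigma$ saturated. By Theorem \ref{main},
\[
e_\tau R_\sigma=p^{-d}e_\tau R^\sigma=p^{-d}e_\tau R^\tau .
\]
Since $R^\tau$ is generated by $e_\tau R^\tau$, we get a saturated inclusion $p^{-d}R^\tau\subset R_\sigma$. Hence $e_\sigma R^\tau=p^de_\sigma R_\sigma=p^de_\sigma R^\sigma$. The claim follows, because $e_\sigma R^\sigma$ generates $R^\sigma$.
\end{proof}

Finally we return to the Frobenius of a single Deligne--Lusztig variety.

\begin{corollary}\label{cor:Frob}
Let $\uw$ be a reduced word for $w$, and let $\uw^\dagger=(s_1^\dagger,\dots,s_r^\dagger)$. The cokernel of
\[
F^*\colon M(\uw^\dagger,w^{-1}\lambda)\longrightarrow M(\uw,\lambda)
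\]
has exponent $p^{\ell(w)}$ and class $\sum_{\beta\in\Phi^+\smallsetminus w\Phi^+}\Sigma(c_\beta(\lambda))$.
\end{corollary}

\begin{proof}
The composite of $r$ successive partial Frobenius maps is $F$. So $F^*$ is the inclusion $M_w\subset M_1$ constructed in the proof of Theorem \ref{thm:position}.
\end{proof}

\end{document}
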